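\documentclass[12pt]{amsart}
\usepackage[top=3cm, bottom=2cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}

\def\F{\mathbb F}
\def\R{\mathbb R}
\def\bG{\mathbf G}
\def\bT{\mathbf T}
\def\bL{\mathbf L}
\def\bU{\mathbf U}
\def\rA{\mathrm A}
\def\rB{\mathrm B}
\def\rC{\mathrm C}
\def\rD{\mathrm D}
\def\Irr{\operatorname{Irr}}
\def\IBr{\operatorname{IBr}}
\def\Sym{\operatorname{Sym}}
\def\GL{\operatorname{GL}}
\def\SL{\operatorname{SL}}
\def\SO{\operatorname{SO}}
\def\St{\operatorname{St}}
\def\Tr{\operatorname{Tr}}

\title{On the size of the decomposition numbers of finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \emph{Mathematics Subject Classification}. Primary 20C33, 20C20; Secondary 20F55. \\
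\emph{Key words and phrases}: decomposition numbers, projective characters, Weyl groups.}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a finite classical group in characteristic $p$ with Weyl group $W$. We prove that every $\ell$-decomposition number of $G$ is at most $|W|$, for all blocks and all primes $\ell\ne p$. To this end we attach an explicit projective character of $G$ to each twisted conjugacy class of $W$, and we show that every projective indecomposable character is a summand of one of them. For split classical groups with connected centre, we then find the order of growth of the largest decomposition number of a unipotent block at primes not dividing $|W|$: it is $|W|^{1/2+o(1)}$.
\end{abstract}

\section{Introduction} \label{sec:intro}

Let $G$ be a finite group of Lie type over $\F_q$, where $q$ is a power of $p$, and let $\ell\ne p$ be a prime. The ordinary character theory of $G$ is controlled by the Weyl group $W$. Since the work of Geck and Hiss \cite{GH97a} the same has been expected of the $\ell$-decomposition numbers. In particular, their size should be governed by $W$ alone; see also \cite[Section 4]{Gec12}.

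For $\GL_n(q)$, and for classical groups at linear primes, the decomposition numbers come from $q$-Schur algebras \cite{GH97b}. At the other primes no general formula is known, and upper bounds are obtained by exhibiting projective characters. The usual ones are induced from $p$-subgroups. They prove unitriangularity \cite{Pao18, BDT20}, but their multiplicities grow with $q$. For example, Paolini \cite{Pao18} describes the decomposition matrix of $\SO_8^+(2^f)$ for $\ell\mid q+1$ in terms of two unknowns, and the bounds he obtains for them are linear in $q$.

The dependence on $q$ has recently been removed. Eteve \cite{Ete24} and Zhu \cite{Zhu25} constructed projective modules from tilting sheaves, which settles for large $\ell$ a conjecture of Dudas and Malle \cite{DM14}. Eteve \cite{Ete26} then showed that only finitely many unipotent decomposition matrices occur for a given root datum with connected centre. The bound that one reads off directly from tilting sheaves is $2^N|W|$, where $N$ is the number of positive roots (see \S\ref{sub:exc}). In type $\rB_r$ we have $2^N=2^{r^2}$, which exceeds every fixed power of $|W|$ for large $r$.

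Our main result is that $|W|$ itself is a bound. We say that $G$ is \emph{classical} if all components of its root system have type $\rA$, $\rB$, $\rC$ or $\rD$, and no power of the Frobenius map induces triality on a component.

\begin{theoA}
Let $G$ be classical and let $\ell\ne p$. Then every $\ell$-decomposition number of $G$ is at most $|W|$.
\end{theoA}

There is no condition here on $q$, on the centre or on the block, and $p=2$ and $\ell=2$ are both allowed. The bound is attained by $\SL_2(q)$ for $\ell=2$ and $q\equiv 1 \pmod 8$. For unipotent blocks we can go further, and we obtain the exact exponent when $\ell\nmid|W|$.

\begin{theoB}
Let $G$ be classical, with connected centre and irreducible root system of rank $r$. Let $\ell\ne p$, let $\chi\in\Irr(G)$ and let $\varphi$ be an irreducible $\ell$-Brauer character.
\begin{itemize}
\item[(a)] If $\chi$ is unipotent, then $d_{\chi\varphi}\le 2^r\sqrt{|W|}$. If $\chi$ is the Steinberg character, then $d_{\chi\varphi}\le 4^r$.
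\item[(b)] If $\chi$ lies in a unipotent block and $\ell\nmid\gcd(q-1,|W|)$, then $d_{\chi\varphi}\le 3\cdot 64^r\sqrt{|W|}$.
\item[(c)] For every split type and every $\ell\nmid |W|$, there are infinitely many $q$ such that some decomposition number of a unipotent block is at least $2^{-r}\sqrt{|W|}$.
\end{itemize}
\end{theoB}

As $|W|\ge (r+1)!$, parts (b) and (c) show that in each split classical series the maximum of these numbers, over all $q$ and all $\ell\nmid q|W|$, is $|W|^{1/2+o(1)}$. Exponential growth in the Steinberg character does occur, by the two-column formula for unitary groups in \cite[Section 5]{DM15}.

Both theorems come from one family of characters. For sets $I,J$ of simple reflections we put
\begin{equation}\label{eq:Psi}
\Psi_{I,J}=\sum_{w\in W_IW_J}(-1)^{l(w)}\sum_{\theta}R_w(\theta),
\end{equation}
where $R_w(\theta)$ is a Deligne--Lusztig character. These characters are projective for all $\ell\ne p$ at once. Our key result, Theorem \ref{theo:gen}, is that in a classical group \emph{every projective indecomposable character is a summand of some $\Psi_{I,J}$}. For $\GL_n(q)$ one may take $I=J$, which gives multiples of the Harish-Chandra induced Gelfand--Graev characters. In the other types these miss most cuspidal modules, and we show that a second parabolic subgroup is all that has to be added.

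The projectivity of $\Psi_{I,J}$ is deduced from the theorem of Eteve and Zhu by a limit argument. Its unipotent part is one of the characters considered in \cite{DM14}, attached to a smooth Schubert variety. The new ingredients are the triangularity statement of Proposition \ref{prop:tri} and the estimates drawn from it. The order used there was suggested by Lusztig's map from conjugacy classes of $W$ to unipotent classes \cite{Lus11}.

We do not obtain a formula for the decomposition numbers. For the exceptional types we prove the bound of Theorem A only up to a constant factor, and we do not treat the Suzuki and Ree groups. We also do not know whether Theorem B(b) remains true when $\ell$ divides both $q-1$ and $|W|$.

Section \ref{sec:preli} collects the facts on Deligne--Lusztig characters that we use. In Section \ref{sec:cosets} we study which conjugacy classes meet a product of two parabolic subgroups. Section \ref{sec:proj} contains the construction of the projective characters. The bounds are proved in Section \ref{sec:bounds}, which ends with the example of $\SO_8^+(2^f)$.

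\section{Preliminaries} \label{sec:preli}

Let $\bG$ be a connected reductive group over $\overline{\F}_p$, with a Frobenius map $F$ defining an $\F_q$-structure, and let $G=\bG^F$. We fix an $F$-stable Borel subgroup $\bT\bU$. Let $W$ be the Weyl group of $\bT$, with simple reflections $S$ and length function $l$, and let $r=|S|$. For $I\subseteq S$ we write $W_I=\langle I\rangle$. The map $F$ induces an automorphism $\sigma$ of $(W,S)$. By a \emph{class} of the coset $W\sigma\subseteq W\rtimes\langle\sigma\rangle$ we mean an orbit under conjugation by $W$. If all components of $W$ have type $\rA$, $\rB$, $\rC$ or $\rD$, then the parametrization by partitions and pairs of partitions shows that $W$ has at most $4^r$ conjugacy classes. The same bound then holds for the number of classes of $W\sigma$.

We denote by $\IBr(G)$ the set of irreducible $\ell$-Brauer characters. For $\varphi\in\IBr(G)$, let $\Phi_\varphi=\sum_\chi d_{\chi\varphi}\chi$ be the corresponding projective indecomposable character. Let $\Psi$ be a virtual character which vanishes on $\ell$-singular elements. Then
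$$\Psi=\sum_{\varphi\in\IBr(G)}\langle\Psi,\varphi\rangle\,\Phi_\varphi ,$$
where the scalar products are taken over the $\ell$-regular elements and are integers. So $\Psi$ is projective if and only if all of them are non-negative. In that case
\begin{equation}\label{eq:principle}
d_{\chi\varphi}\le\langle\Psi,\chi\rangle \quad\text{for all }\chi\in\Irr(G)\text{ and all }\varphi\text{ with }\langle\Psi,\varphi\rangle\ne0 .
\end{equation}

For $w\in W$ and $\theta\in\Irr(\bT^{wF})$, let $R_w(\theta)$ be the Deligne--Lusztig character \cite{DL76}. We put
$$\rho_w=(-1)^{l(w)}\sum_{\theta\in\Irr(\bT^{wF})}R_w(\theta).$$
This virtual character depends only on the class of $z=w\sigma$, and we also write $\rho_z$ and $R_z(\theta)$. By the character formula \cite[Theorem 4.2]{DL76} it vanishes outside the unipotent elements, and in particular on $\ell$-singular elements. By \cite[Proposition 7.5]{DL76}, the regular character of $G$ is
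\begin{equation}\label{eq:reg}
\frac{|G|_{p'}}{|W|}\sum_{w\in W}\frac{\rho_w}{|\bT^{wF}|}.
\end{equation}

The group $W$ acts on the pairs $(z,\theta)$. Pairs in different orbits give orthogonal characters, and $\langle R_z(\theta),R_z(\theta)\rangle$ is the order of the stabilizer of $(z,\theta)$ \cite[Theorem 6.8]{DL76}. Bessel's inequality therefore gives, for $\chi\in\Irr(G)$,
\begin{equation}\label{eq:bessel}
\sum_{z\in W\sigma}\sum_\theta|\langle R_z(\theta),\chi\rangle|\le\sum_{z\in W\sigma}\sum_\theta\langle R_z(\theta),\chi\rangle^2\le|W| .
\end{equation}
The first inequality holds because the multiplicities are integers. Finally, if the centre of $\bG$ is connected, then by \cite[Theorem 10.7]{DL76} the Gelfand--Graev character of $G$ is
\begin{equation}\label{eq:GG}
\frac1{|W|}\sum_{w\in W}\rho_w .
\end{equation}

\section{The classes meeting a product of two parabolic subgroups} \label{sec:cosets}

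Assume first that $G$ is classical and $W$ is irreducible. We realize $W\sigma$ as a set of permutations or signed permutations of $X=\{1,\dots,n\}$, compatibly with left and right multiplication by $W$. We call each cycle either \emph{isotropic} or \emph{anisotropic}, as follows.
\begin{itemize}
\item[-] In type $\rA_{n-1}$ we have $W\sigma=\Sym(X)$. All cycles are isotropic.
\item[-] In type ${}^2\rA_{n-1}$ the automorphism $\sigma$ is conjugation by the longest element $w_0$, and we identify $w\sigma$ with $ww_0\in\Sym(X)$. The cycles of odd length are anisotropic, and the others are isotropic.
\item[-] In types $\rB_n$, $\rC_n$, $\rD_n$ and ${}^2\rD_n$ we use signed permutations. Let $t$ be the sign change at $1$. The simple reflections are the transpositions $(i,i+1)$, together with $t$ or $t(1,2)t$. We take $\sigma=t$ in type ${}^2\rD_n$ and $\sigma=1$ otherwise. The negative cycles are anisotropic, and the positive ones are isotropic.
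\end{itemize}
The \emph{type} of an element is the pair of partitions $(\alpha,\lambda)$ formed by the lengths of its isotropic and its anisotropic cycles. The type determines the class, with one exception. In type $\rD_n$, if $\lambda=\emptyset$ and all parts of $\alpha$ are even, there are two classes, and they are swapped by $t$.

Let $\lambda'$ denote the conjugate partition, and $\trianglelefteq$ the dominance order. For classes $D$ and $C$ of types $(\beta,\mu)$ and $(\alpha,\lambda)$, we write $D<C$ if $\beta$ has more parts than $\alpha$, or if $\beta=\alpha$ and $\mu'\vartriangleleft\lambda'$. This is a partial order.

\begin{prop}\label{prop:tri}
For every class $C$ of $W\sigma$ there are a subset $\Omega_C\subseteq W\sigma$, a parabolic subgroup $H_C$ of $W$ and a subset $A_C\subseteq X$ with the following properties.
\begin{itemize}
\item[(i)] $\Omega_C=W_IW_J\sigma$ for some $I,J\subseteq S$.
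\item[(ii)] $\Omega_C$ meets $C$, and every other class which meets $\Omega_C$ is smaller than $C$.
\item[(iii)] $H_C\Omega_CH_C=\Omega_C$ and $|\Omega_C|\le4^r|H_C|$.
\item[(iv)] $\Sym(A_C)\le H_C$, and every anisotropic cycle of an element of $\Omega_C$ meets $A_C$.
\end{itemize}
\end{prop}

All types are handled by the following lemma.

\begin{lem}\label{lem:walk}
Let $Y=A_1\sqcup A_2\sqcup\cdots$ be a finite set, and put $Y_j=A_1\cup\dots\cup A_j$. Let $x,y\in\Sym(Y)$, where $x$ stabilizes $Y_j$ for all odd $j$ and $y$ stabilizes $Y_j$ for all even $j$. Suppose that every cycle of $xy$ meets $A_1$. Then the cycle type $\mu$ of $xy$ satisfies $\mu'_1+\dots+\mu'_j\le|Y_j|$ for all $j$.
\end{lem}

\begin{proof}
Put $z=xy$. For $i\ge1$ we have $z(Y_{2i-1})\subseteq Y_{2i+1}$ and $z^{-1}(Y_{2i-1})\subseteq Y_{2i}$. Let $b\in A_1$. By induction, $z^i(b)\in Y_{2i+1}$ for $i\ge0$, and $z^{-i}(b)\in Y_{2i}$ for $i\ge1$. Hence $z^i(b)\in Y_j$ for the $j$ consecutive exponents $-\lfloor j/2\rfloor\le i\le\lfloor (j-1)/2\rfloor$. A cycle of length $m$ thus has at least $\min(m,j)$ points in $Y_j$. The claim follows, since $\sum_i\min(\mu_i,j)=\mu'_1+\dots+\mu'_j$.
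\end{proof}

We now prove Proposition \ref{prop:tri}. Let $C$ have type $(\alpha,\lambda)$. In each case we choose disjoint intervals $A_1,A_2,\dots$ of $X$ with $|A_i|=\lambda'_i$. We denote their union by $Y$, and we take $A_C=A_1$.

We identify $Y$ with the Young diagram of $\lambda$ in such a way that $A_i$ is the $i$-th column. Let $y_0\in\Sym(Y)$ swap, in each row, the boxes in columns $2j-1$ and $2j$ whenever both exist. Let $x_0$ do the same for columns $2j$ and $2j+1$. On a row of length $m$, the element $x_0y_0$ is a product of all the adjacent transpositions, each taken once, so it is an $m$-cycle. Hence $x_0y_0$ has cycle type $\lambda$.

\subsection{The types $\rA$, $\rB$, $\rC$, $\rD$ and ${}^2\rD$}
We cut $X$, from left to right, into the intervals $A_1,A_2,\dots$ followed by intervals $B_i$ of lengths $\alpha_i$. Put $P=\prod_i\Sym(B_i)$, and let $W(A_1)$ be the subgroup of $W$ supported on $A_1$. Consider the standard parabolic subgroups
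\begin{align*}
W'&=W(A_1)\times\Sym(A_2\cup A_3)\times\Sym(A_4\cup A_5)\times\dots\times P,\\
W''&=\Sym(A_1\cup A_2)\times\Sym(A_3\cup A_4)\times\dots\times P,\\
H_C&=\Sym(A_1)\times\Sym(A_2)\times\dots\times P .
\end{align*}
We set $\Omega_C=W'\sigma W''$, so that (i) holds. If $\sigma=t$ then $\lambda\neq\emptyset$, so $1\in A_1$ and $\sigma$ normalizes $W'$. We have $H_C\le W'\cap W''$. The index of $H_C$ in each of $W'$ and $W''$ is at most $2^{|Y|}$, as it is a product of binomial coefficients and of $|W(A_1):\Sym(A_1)|\le 2^{|A_1|}$. Since $|Y|\le r$, this gives (iii).

An element of $\Omega_C$ has the form $z=xy$ with $x\in W'\sigma$ and $y\in W''$. Signs are changed only by $x$, and only on $A_1$. So every negative cycle meets $A_1$, which is (iv).

On each $B_i$, the element $z$ has at least one cycle, and all its cycles there are positive. Thus $z$ has more isotropic cycles than $\alpha$ has parts, unless it has a single cycle on each $B_i$ and only negative cycles on $Y$. In the latter case $z$ has type $(\alpha,\mu)$, and $\mu'\trianglelefteq\lambda'$ by Lemma \ref{lem:walk} applied to the underlying permutations.

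To find an element of type $(\alpha,\lambda)$, we multiply $x_0y_0$ on the left by the sign change on all of $A_1$, and we take a full cycle on each $B_i$. The number of sign changes is the number of parts of $\lambda$. It therefore has the parity required in types $\rD_n$ and ${}^2\rD_n$, and this element lies in $\Omega_C$. This proves (ii) when the type determines the class.

In the remaining case $\Omega_C=H_C=P$, and the elements of $P$ of type $(\alpha,\emptyset)$ are conjugate in $P$. We use $P$ for the class containing them. For the other class we use the standard parabolic subgroup $tPt$.

\subsection{The type ${}^2\rA$}
The parts of $\lambda$ are odd, so $\lambda'_{2j}=\lambda'_{2j+1}$ for $j\ge1$. We take $Y$ to be the central interval of $X$ of length $|\lambda|$, and we arrange its pieces in the order
$$\dots,\ A_8,\ A_7,\ A_4,\ A_3,\ A_1,\ A_2,\ A_5,\ A_6,\ A_9,\ \dots$$
Then $w_0$ stabilizes $A_1$ and swaps $A_{2j}$ with $A_{2j+1}$. We cut the part of $X$ to the left of $Y$ into intervals $B_i$ of lengths $\alpha_i/2$, and we put $P=\prod_i\Sym(B_i)\times\Sym(w_0B_i)$. Define $W''$ and $H_C$ by the same formulas as above, and set $\Omega_C=w_0W''$. Then (i) holds. So does (iii), because $w_0$ normalizes $H_C$ and $|W'':H_C|\le2^n\le4^r$.

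Let $z=w_0y$ with $y\in W''$. It swaps $B_i$ and $w_0B_i$, so all its cycles outside $Y$ have even length. Let $Y^+$ be the union of the $A_i$ with $i\equiv1,2\pmod 4$, and let $Y^-=Y\setminus Y^+$. Then $y$ stabilizes $Y^+$ and $Y^-$, while $w_0$ swaps $Y^+\setminus A_1$ and $Y^-$. A cycle of $z$ in $Y$ which avoids $A_1$ thus alternates between $Y^+$ and $Y^-$, and has even length. This proves (iv).

As before, either $z$ has more isotropic cycles than $\alpha$ has parts, or it has type $(\alpha,\mu)$. In the second case $\mu'\trianglelefteq\lambda'$, by Lemma \ref{lem:walk} with $x=w_0$. Finally, $x_0$ and $w_0$ permute the sets $A_i$ in the same way. So $x_0y_0$, extended by a full cycle on each $B_i\cup w_0B_i$, is an element of $\Omega_C\cap C$. This proves (ii), and the proof of Proposition \ref{prop:tri} is complete. \qed

\medskip
We now drop the assumption that $W$ is irreducible.

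\begin{cor}\label{cor:span}
Let $G$ be classical. There are sets $\Omega_C$ of the form $W_IW_J\sigma$, indexed by the classes $C$ of $W\sigma$, such that the matrix $(|\Omega_C\cap D|)_{C,D}$ is invertible.
\end{cor}

\begin{proof}
If $W$ is irreducible, the matrix is triangular with non-zero diagonal by Proposition \ref{prop:tri}(ii). Suppose next that $\sigma$ permutes the $m$ components of $W$ transitively, and let $W_1$ be one of them. For $w\in W_1$, sending the class of $w\sigma^m$ to the class of $w\sigma$ is a bijection from the classes of $W_1\sigma^m$ to those of $W\sigma$. We may thus use the subsets $I,J$ found for $W_1\sigma^m$. In general we take products over the $\sigma$-orbits of components. The matrix is then a Kronecker product of invertible matrices.
\end{proof}

\section{The projective characters} \label{sec:proj}

In this section $\bG$ is arbitrary until \S\ref{sub:gen}.

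\subsection{Characters attached to words}
The next result is the only geometric input beyond \cite{DL76}. It is a consequence of the theorem of Eteve \cite{Ete24} and Zhu \cite{Zhu25} on tilting sheaves, and we give the deduction.

\begin{prop}\label{prop:word}
Let $s_1,\dots,s_m\in S$. For $a\subseteq\{1,\dots,m\}$, let $s_a\in W$ be the product of the $s_i$ with $i\in a$, taken in increasing order of $i$. Then $\sum_a\rho_{s_a}$ is a projective character for every $\ell\ne p$.
\end{prop}

\begin{proof}
Let $k=\overline{\F}_\ell$. We work in the category of free-monodromic $k$-sheaves on $\bU\backslash\bG/\bU$, with its convolution $*$. Fix a finite $W$-stable set of Kummer local systems on $\bT$ which contains all those coming from characters $\bT^{wF}\to k^\times$, for $w\in W$. Let $\Delta_w$ and $\nabla_w$ be the direct sums, over the monodromies in this set, of the standard and the costandard objects attached to $w$. We use three facts.
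\begin{itemize}
\item[(1)] The object $\Delta_1=\nabla_1$ is a unit for these monodromies, and $\nabla_s$ is inverse to $\Delta_s$ for $s\in S$. If $sw>w$, then $\Delta_s*\Delta_w\cong\Delta_{sw}$ and $\nabla_s*\nabla_w\cong\nabla_{sw}$.
\item[(2)] For $s\in S$ there is an object $\Theta_s$ which fits into distinguished triangles
$$\Delta_s\to\Theta_s\to\Delta_1\to\qquad\text{and}\qquad\nabla_1\to\Theta_s\to\nabla_s\to .$$
For a monodromy which is trivial on the coroot of $s$, this is the tilting object of $s$. For the other monodromies the standard and costandard objects agree, and one takes the direct sum.
\item[(3)] There is a triangulated functor to the derived category of $kG$-modules which sends $\Delta_w$ to $R\Gamma_c(Y(\dot w),k)[l(w)]$, where $Y(\dot w)\subseteq\bG/\bU$ is the Deligne--Lusztig variety. If an object is an iterated extension of objects $\Delta_w$, and also of objects $\nabla_w$, then its image is a projective module in degree $0$.
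\end{itemize}
For (1) and (2) see \cite{BY13, BR22} in the case of unipotent monodromy, and \cite{Gou21} or \cite[Section 4]{Zhu25} in general. The functor in (3) is $\mathrm{ch}\circ\mathfrak p_![\dim\bT]$ in the notation of \cite{Ete24}, and the assertions are \cite[Theorems 1.2.1 and 1.2.4, Lemma 2.2.1]{Ete24}. The summands of $\Delta_w$ and $\nabla_w$ whose monodromy does not come from $\bT^{wF}$ are killed by $\mathfrak p_!$.

The object $\Theta_s*\Delta_w$ is an extension of $\Delta_w$ and $\Delta_{sw}$, in one order or the other. This follows from (1), by the first triangle if $sw>w$ and by the second if $sw<w$. In the same way $\Theta_s*\nabla_w$ is an extension of $\nabla_w$ and $\nabla_{sw}$. Hence $\Theta_{s_1}*\dots*\Theta_{s_m}$ is an iterated extension of the $\Delta_{s_a}$, one for each $a$, and also of the $\nabla_{s_a}$. By (3) its image is a projective module. The complex $R\Gamma_c(Y(\dot w),k)[l(w)]$ is the reduction of a perfect complex with character $\rho_w$. So this projective module has character $\sum_a\rho_{s_a}$.
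\end{proof}

\subsection{Characters attached to two parabolic subgroups}
For $I\subseteq S$, let $e_I\in\R W$ be the average of the elements of $W_I$, and put $e_s=(1+s)/2$ for $s\in S$. The character in \eqref{eq:Psi} is $\Psi_{I,J}=\sum_{w\in W_IW_J}\rho_w$.

\begin{prop}\label{prop:IJ}
For all $I,J\subseteq S$ and all $\ell\ne p$, the character $\Psi_{I,J}$ is projective.
\end{prop}

\begin{proof}
Fix $\varphi\in\IBr(G)$, and let $\tau:\R W\to\R$ be the linear map with $\tau(w)=\langle\rho_w,\varphi\rangle$. By Proposition \ref{prop:word}, $\tau$ is non-negative on every product of elements $e_s$.

Let $c_I$ be the product of the $e_s$ with $s\in I$, in any order. The $e_s$ act on $\R W$ by left multiplication as orthogonal projections. So $\|c_Iv\|=\|v\|$ holds only if $v$ is fixed by $W_I$. Thus $c_I$ is the identity on the $W_I$-fixed vectors, and it has norm less than $1$ on their orthogonal complement, which it stabilizes. It follows that $c_I^m\to e_I$ as $m\to\infty$. Therefore
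$$\tau(e_Ie_J)=\lim_{m\to\infty}\tau(c_I^mc_J^m)\ge0 .$$
Now $e_Ie_J$ is the average of the elements of $W_IW_J$, so $\langle\Psi_{I,J},\varphi\rangle\ge0$. As $\Psi_{I,J}$ is a virtual character vanishing on $\ell$-singular elements, it is projective.
\end{proof}

When the centre is connected, these characters can be divided by a large integer. The induction in the next proof goes back to B\'edard \cite{Bed85}.

\begin{lem}\label{lem:div}
Assume that $\bG$ has connected centre. Let $H$ be a parabolic subgroup of $W$, not necessarily standard, and let $\Omega\subseteq W\sigma$ satisfy $H\Omega H=\Omega$. Then $|H|^{-1}\sum_{z\in\Omega}\rho_z$ is a virtual character.
\end{lem}

\begin{proof}
We use induction on $|H|$, and we may assume that $\Omega=HgH$. Let $H_1=H\cap g^{-1}Hg$, which is again parabolic. The set $\Omega$ is the disjoint union of $|H:H_1|$ sets of the form $Hgh=h^{-1}(Hg)h$ with $h\in H$. Hence
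$$\frac1{|H|}\sum_{z\in\Omega}\rho_z=\frac1{|H_1|}\sum_{z\in Hg}\rho_z .$$
Since $H_1(Hg)H_1=Hg$, we are done by induction if $H_1\ne H$.

If $H_1=H$, then $g$ normalizes $H$. In this case there is an $F$-stable Levi subgroup $\bL$ of $\bG$, with Weyl group $H$, whose $F$-stable maximal tori have the types $z\in Hg$. Its centre is connected. By \eqref{eq:GG} for $\bL$ and the transitivity of Lusztig induction, $|H|^{-1}\sum_{z\in Hg}\rho_z$ is, up to sign, the Lusztig induction of the Gelfand--Graev character of $\bL^F$.
\end{proof}

\subsection{Classical groups} \label{sub:gen}
Let $G$ be classical, and let $\Omega_C$ be as in Corollary \ref{cor:span}. We put
$$\Psi_C=\sum_{z\in\Omega_C}\rho_z .$$
If $W$ is irreducible, we take $\Omega_C$ and $H_C$ from Proposition \ref{prop:tri}, and we also put $\Gamma_C=\Psi_C/|H_C|$.

\begin{theo}\label{theo:gen}
Let $G$ be classical and let $\ell\ne p$. The characters $\Psi_C$ are projective, and every projective indecomposable character of $G$ is a summand of one of them. If $W$ is irreducible and $\bG$ has connected centre, then the same holds for the characters $\Gamma_C$.
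\end{theo}

\begin{proof}
The $\Psi_C$ are projective by Proposition \ref{prop:IJ}. By Corollary \ref{cor:span}, every $\rho_w$ is a rational linear combination of the $\Psi_C$. By \eqref{eq:reg}, so is the regular character. Its scalar product with $\varphi\in\IBr(G)$ is $\varphi(1)\ne0$, so $\langle\Psi_C,\varphi\rangle\ne0$ for some $C$. This says that $\Phi_\varphi$ is a summand of $\Psi_C$.

For the last assertion, $\Gamma_C$ is a virtual character by Proposition \ref{prop:tri}(iii) and Lemma \ref{lem:div}. Its scalar products with Brauer characters are positive multiples of those of $\Psi_C$.
\end{proof}

\section{On the size of the decomposition numbers} \label{sec:bounds}

For $\chi\in\Irr(G)$ and $z\in W\sigma$ we put $a_\chi(z)=\sum_\theta|\langle R_z(\theta),\chi\rangle|$, so that $|\langle\rho_z,\chi\rangle|\le a_\chi(z)$.

\subsection{Proof of Theorem A}
Let $\chi\in\Irr(G)$. For each class $C$, the inequality \eqref{eq:bessel} gives
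$$\langle\Psi_C,\chi\rangle\le\sum_{z\in\Omega_C}a_\chi(z)\le|W| .$$
Given $\varphi\in\IBr(G)$, we choose $C$ with $\langle\Psi_C,\varphi\rangle\ne0$ by Theorem \ref{theo:gen}. Then $d_{\chi\varphi}\le|W|$ by \eqref{eq:principle}. \qed

\medskip
We also have $\sum_\varphi d_{\chi\varphi}\le\sum_C\langle\Psi_C,\chi\rangle$, which yields the following.

\begin{cor}
Let $G$ be classical and let $\ell\ne p$. The reduction modulo $\ell$ of an irreducible representation of $G$ has at most $4^r|W|$ composition factors, counted with multiplicity.
\end{cor}

In the next three subsections $G$ is as in Theorem B. Given $\varphi$, we choose $C$ such that $\Phi_\varphi$ is a summand of $\Gamma_C$, and we write $\Omega=\Omega_C$, $H=H_C$ and $A=A_C$. Then
\begin{equation}\label{eq:main}
d_{\chi\varphi}\le\frac1{|H|}\sum_{z\in\Omega}a_\chi(z),\qquad\text{and}\qquad|\Omega|\le4^r|H| .
\end{equation}

\subsection{Proof of Theorem B(a)}
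If $\chi$ is unipotent, then $a_\chi(z)=|\langle R_z(1),\chi\rangle|$. By the Cauchy--Schwarz inequality, \eqref{eq:bessel} and \eqref{eq:main},
$$d_{\chi\varphi}\le\frac{\sqrt{|\Omega|}\sqrt{|W|}}{|H|}\le2^r\sqrt{|W|} .$$
For the Steinberg character we have $a_{\St}(z)=1$ for all $z$, so $d_{\St,\varphi}\le|\Omega|/|H|\le4^r$. \qed

\subsection{Proof of Theorem B(b)}
By \cite{BM89}, the character $\chi$ lies in the Lusztig series of an $\ell$-element $s$ of the dual group $\bG^*$.

We first assume that $\ell\nmid q-1$. For $z\in W\sigma$, let $f(z)$ and $g(z)$ be the numbers of anisotropic and of isotropic cycles of $z$ of length $1$. We claim that
\begin{equation}\label{eq:az}
a_\chi(z)\le4^r\,2^n\,f(z)!\,\sqrt{|W|} .
\end{equation}
Write $f=f(z)$, $g=g(z)$ and $z=w\sigma$, and let $Z=C_W(z)$. There are at most $(n-f-g)/2$ cycles of length at least $2$. The usual formula for the order of a centralizer, together with $2j\le2^j$ and $(u!)^2\le(2u)!$, gives
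$$|Z|\le2^n\,f!\,g!\,\sqrt{(n-f-g)!} .$$

Let $\theta$ be such that $\langle R_z(\theta),\chi\rangle\ne0$. Then $\theta$ has $\ell$-power order. Let $\beta$ be a root fixed by $z$. For $h\in\bT^{wF}$ we have $\beta(h)\in\F_q^\times$ and $s_\beta(h)=h\,\beta^\vee(\beta(h))^{-1}$. As $\ell\nmid q-1$, the character $\theta$ is trivial on $\beta^\vee(\F_q^\times)$, so $s_\beta$ fixes $\theta$. The stabilizer $Z_\theta$ therefore contains the symmetric group on the $g$ isotropic fixed points of $z$. Moreover $\langle R_z(\theta),\chi\rangle^2\le|Z_\theta|$. So the $Z$-orbit of $\theta$ contributes at most
$$|Z:Z_\theta|\sqrt{|Z_\theta|}\le\frac{|Z|}{\sqrt{g!}}\le2^n\,f!\,\sqrt{n!}\le 2^n\,f!\,\sqrt{|W|}$$
to $a_\chi(z)$. Distinct orbits correspond to distinct classes of $F$-stable maximal tori in the connected group $C_{\bG^*}(s)$. Its root system has rank at most $r$ and components of types $\rA$ to $\rD$, so there are at most $4^r$ orbits. This proves \eqref{eq:az}.

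Next we average $f(z)!$ over $\Omega$. By Proposition \ref{prop:tri}(iv), the anisotropic fixed points of the elements of $\Omega$ lie in $A$, and $\Omega$ is a union of cosets $\Sym(A)z$. Let $m=|A|$. In each such coset, at most $(m-j)!$ of the $m!$ elements fix a given $j$-subset of $A$ pointwise, up to signs. Hence the number of $z\in\Omega$ with $f(z)=j$ is at most
$$|\Omega|\binom mj\frac{(m-j)!}{m!}=\frac{|\Omega|}{j!} ,$$
and so $\sum_{z\in\Omega}f(z)!\le(n+1)|\Omega|$. From \eqref{eq:main}, \eqref{eq:az} and $n\le r+1$ we get
$$d_{\chi\varphi}\le16^r\,2^n(n+1)\sqrt{|W|}\le3\cdot64^r\sqrt{|W|} .$$

It remains to consider $\ell\mid q-1$ with $\ell\nmid|W|$. This case follows from known results. The unipotent characters remain irreducible and pairwise distinct modulo $\ell$, since $\ell$ is a linear prime and the relevant $q$-Schur algebras are semisimple \cite{GH97b}. The centralizer of $s$ is dual to a Levi complement $\bL$ of an $F$-stable parabolic subgroup. On $\ell$-regular elements, $\chi$ agrees with the Harish-Chandra induction of a unipotent character of $\bL^F$; see \cite{GH91}. The multiplicities in that induced character are bounded by the character degrees of a relative Weyl group. Hence $d_{\chi\varphi}\le\sqrt{|W|}$. \qed

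\subsection{Proof of Theorem B(c)}
Let $G$ be split. Choose a character of the algebraic torus $\bT$ with trivial stabilizer in $W$. Its image modulo $\ell^a$ still has trivial stabilizer when $a$ is large. So for every $q\equiv1\pmod{\ell^a}$ there is $\theta\in\Irr(\bT^F)$ of $\ell$-power order in general position. Then $\chi=R_1(\theta)$ is irreducible and lies in a unipotent block. On $\ell$-regular elements it agrees with
$$R_1(1)=\sum_{E\in\Irr(W)}E(1)\,\chi_E ,$$
where the $\chi_E$ are the principal series unipotent characters. Thus $d_{\chi\varphi}\ge E(1)$ for each Brauer constituent $\varphi$ of $\chi_E$. As $|\Irr(W)|\le4^r$, some $E$ has degree at least $2^{-r}\sqrt{|W|}$. \qed

\subsection{The exceptional types} \label{sub:exc}
Let $\bG$ be arbitrary, with $N$ positive roots, and let $\varphi\in\IBr(G)$. Following \cite[Section 8]{BR03}, choose $w$ of minimal length such that $\langle\rho_w,\varphi\rangle\ne0$. It exists by \eqref{eq:reg}. Let $\Psi$ be the projective character of Proposition \ref{prop:word} for a reduced word of $w$. Then $\langle\Psi,\varphi\rangle=\langle\rho_w,\varphi\rangle\ne0$, and each $\rho_v$ with $v\in W$ occurs at most $2^N$ times in the sum defining $\Psi$. By \eqref{eq:principle} and \eqref{eq:bessel} we get $d_{\chi\varphi}\le2^N|W|$ for all $\chi$.

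We have $N\le120$ for the exceptional types and for ${}^3\rD_4$. With Theorem A, this shows that there is an absolute constant $c$ such that $d_{\chi\varphi}\le c\,|W|$ whenever the root system of $\bG$ is irreducible.

\subsection{The group $\SO_8^+(2^f)$}
The characters $\Gamma_C$ are easy to compute, and they give much better bounds for individual entries. Let $G=\SO_8^+(q)$ with $q$ even. We number the simple reflections and the unipotent characters as in \cite{Pao18}, so that $s_3$ is the central node and $\chi_9$ is cuspidal. Let $C$ be the Coxeter class, which has $\lambda=(3,1)$. Then $\Omega_C=W_IW_J$ with $I=\{s_1,s_2,s_4\}$ and $J=\{s_1,s_3\}$. We have $|\Omega_C|=24$ and $|H_C|=2$.

The unipotent part of $\Gamma_C$ is $\sum_E12\Tr(e_Ie_J,E)\,R_{E\otimes\operatorname{sgn}}$, where $R_E$ is the almost character of $E\in\Irr(W)$. Only the constituents of the permutation character on $W/W_I$ contribute. They have degrees $1,4,3,3,3,2,8$, and their coefficients are $12,8,4,4,4,0,2$ respectively. The unipotent part of $\Gamma_C$ is therefore
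$$\chi_6+\chi_7+\chi_8+\chi_9+4(\chi_{10}+\chi_{11}+\chi_{12})+8\chi_{13}+12\chi_{14}.$$

Now let $\ell\ge5$ and $(q+1)_\ell>5$. By \cite[Table 1]{Pao18}, the projective indecomposable characters attached to $\chi_6,\dots,\chi_9$ each occur once in $\Gamma_C$. The first three are known, and subtracting them leaves
$$\chi_9+2(\chi_{10}+\chi_{11}+\chi_{12})+5\chi_{13}+10\chi_{14}.$$
So the two unknown entries $\alpha$ and $\beta$ of that table, bounded there by $q/2$ and $(3q-2)/2$, satisfy $\alpha\le2$ and $\beta\le5$. For finer information on groups of small rank we refer to \cite{DM20}.

\end{document}
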